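\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title[Decay of correlations for the Weil--Petersson flow]{Sharp decay of correlations and the central limit theorem for the Weil--Petersson flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that correlations for the Weil--Petersson geodesic flow are $O(t^{-8+\eps})$ on every moduli space of hyperbolic surfaces. The exponent $8$ is optimal whenever the complex dimension is at least two. We also obtain the central limit theorem and the weak invariance principle for all bounded H\"older observables.
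\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the exponent at which the Weil--Petersson (WP) geodesic flow mixes. Consider the moduli space of hyperbolic surfaces of genus $g$ with $n$ cusps, where $3g-3+n\ge1$. Let $g_t$ be the WP geodesic flow on its unit tangent bundle $M$, and let $\mu$ be the Liouville probability measure. For $0<\eta\le1$, let $\|\phi\|_\eta$ be the supremum of $|\phi|$ plus its $\eta$--H\"older constant for the Sasaki distance. Put $\|\phi\|_{\eta,m}=\sum_{k\le m}\|\partial_t^k\phi\|_\eta$, where $\partial_t$ is the derivative along the flow.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $m$ such that, for every $\eta\in(0,1]$, there is $C$ with
$$
\left|\int_M\phi\cdot(\psi\circ g_t)\,d\mu-\int_M\phi\,d\mu\int_M\psi\,d\mu\right|
\le C\,\frac{\|\phi\|_\eta\|\psi\|_{\eta,m}}{t^{8-\eps}}
$$
for all $\phi,\psi:M\to\R$ and all $t>0$.
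\end{theorem}

\begin{theorem}\label{thm:clt}
Let $\phi:M\to\R$ be bounded and H\"older with mean zero, and let $\phi_t=\int_0^t\phi\circ g_s\,ds$. Then $\sigma^2=\lim t^{-1}\int\phi_t^2\,d\mu$ exists, and the processes $(T^{-1/2}\phi_{Tt})_{0\le t\le1}$ converge weakly in $C([0,1])$ to a Brownian motion with variance $\sigma^2$. Moreover, $\sigma=0$ if and only if $\phi$ is an $L^2$ coboundary.
\end{theorem}

\begin{remark}\label{rmk:sharp}
If $3g-3+n\ge2$, the number $8$ in Theorem \ref{thm:main} cannot be increased. This follows from a construction of Burns, Masur, Matheus and Wilkinson \cite{BMMW1}. In the notation of Section \ref{sec:geometry}, the vectors $v$ with $x_\alpha\le x$ and $|P_\alpha v|\le x^2$ for some curve $\alpha$ have measure $\approx x^8$, and they keep $x_\alpha\le2x$ for a time $c/x$. A bump function $\phi$ of this set has $\|\phi\|_\eta\ll x^{-2\eta}$. Its correlation at time $c/x$ with a fixed compactly supported bump function has size $\approx x^8$. Thus the exponent is at most $8+2\eta$. We do not know whether $\eps$ can be removed.
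\end{remark}

Geodesic flows on closed negatively curved manifolds mix exponentially \cite{Li}. When the curvature may vanish, the ergodicity problem for surfaces was settled only recently \cite{RRW}. Lima, Matheus and Melbourne \cite{LMM1} obtained polynomial decay and the central limit theorem for surfaces with a neck of revolution with profile $1+|s|^r$; see also \cite{LMM2}. The WP metric is negatively curved but incomplete, and its curvatures approach both $0$ and $-\infty$ at the boundary. Burns, Masur and Wilkinson \cite{BMW} proved that its flow is Bernoulli. It mixes exponentially if $3g-3+n=1$ \cite{BMMW2}, and at most polynomially otherwise \cite{BMMW1}. Finding the rate in the latter case is posed as an open problem in \cite[Remark 4.4]{Ma}. To our knowledge, neither the exponent nor the central limit theorem was known there.

The slow orbits of Remark \ref{rmk:sharp} are analogous to those of the neck with $r=4$ in \cite{LMM1}. There the transitions through the neck are computed from the Clairaut relation, and the return map is shown to satisfy the Chernov axioms \cite{CZ}. In moduli space the transitions cannot be computed. The boundary strata cross one another, and each carries its own singular flow. The main difficulty is to exclude orbits that linger near the boundary by moving from one stratum to the next.

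We do this with two estimates. The first is a Clairaut relation with exponentially small error (Lemma \ref{lem:clairaut}). It shows that the rays of a wavefront which come close to a stratum form a very thin slab. The second is a distortion bound (Lemma \ref{lem:adm}), which holds on a scale larger than the width of the slab. This bound is insensitive to curves that stay short throughout. Together they show that frequent approaches to the boundary are superpolynomially unlikely. To deduce decay of correlations, we let two independent orbits exchange their futures when they meet.

The last step is a form of coupling, in the spirit of Young \cite{Yo}. The use of temporal distances to control the flow direction goes back to Chernov \cite{Ch} and Dolgopyat \cite{Do}. The geometric input is due mainly to Wolpert and to Wolf, and is listed in Section \ref{sec:geometry}.

Section \ref{sec:distortion} contains the distortion bounds. Section \ref{sec:passages} studies passages near the boundary, and Section \ref{sec:meetings} constructs meetings of orbits. Both theorems are proved in Section \ref{sec:conclusion}.

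\section{Weil--Petersson geometry}\label{sec:geometry}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on $(g,n)$ and on parameters that have been fixed. We write $a\ll b$ if $|a|\le Cb$, and $a\approx b$ if $a\ll b\ll a$.

\subsection{Known facts}

Let $\T$ be the Teichm\"uller space, and let $\Gamma$ be a level subgroup of the mapping class group that acts freely. Observables lift to finite covers, so from now on $M=T^1(\T/\Gamma)$.

A tangent vector $u$ at $X\in\T$ is a harmonic Beltrami differential on $X$. We write $|u|$ for its WP norm and $\|u\|$ for its supremum norm. A \emph{curve} is a simple closed geodesic $\alpha$ on $X$, of length $\ell_\alpha$.

\head{Depth} Put $x_\alpha=\ell_\alpha^{1/2}$ and $\rho=\min\{1,\min_\alpha x_\alpha\}$. Call $\alpha$ \emph{short} if $x_\alpha\le1$. Let $\lambda_\alpha=\nabla x_\alpha$, and let $P_\alpha$ be the orthogonal projection onto $\mathbb C\lambda_\alpha$.

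\medskip
There are at most $3g-3+n$ short curves. We use the following results.

\begin{enumerate}[(G1)]
\item The metric is K\"ahler and negatively curved. Any two points $p,q\in\T$ are joined by a unique geodesic $[p,q]$, so distance functions are convex. Each $x_\alpha$ is convex along geodesics \cite{W87,W08}.

\item For distinct short curves, $|\lambda_\alpha|\approx1$ and $|P_\alpha P_\beta|\ll x_\alpha^3x_\beta^3$. Moreover, uniformly for bounded $x_\alpha$ \cite{W08},
$$
\nabla_u\lambda_\alpha=3x_\alpha^{-1}\la u,i\lambda_\alpha\ra\, i\lambda_\alpha+E_\alpha(u),\qquad |E_\alpha(u)|\ll x_\alpha^3|u|.
$$
In particular $\rho$ is Lipschitz and $|\nabla P_\alpha|\ll x_\alpha^3$.

\item $\|u\|\approx|u|+\sum_{\alpha\text{ short}}|P_\alpha u|/x_\alpha$ \cite{W17}.

\item The map $w\mapsto X^w$, $\|w\|<c$, is a holomorphic chart, called the \emph{Bers chart} at $X$. The first derivatives of the metric vanish at its origin \cite{Ah}. If $\partial$ denotes differentiation in directions of supremum norm one, then on this ball
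$$
|\partial^k\la a,b\ra_w|\le C_k|a||b|,\qquad|\partial^k\ell_\alpha|\le C_k\ell_\alpha .
$$
See \cite{W17}.\footnote{Both bounds are Cauchy estimates on quasi-Fuchsian space, as in \cite{Mc}. Complex length is holomorphic there, with positive real part. Ahlfors' integral for the metric, with kernel $(z-z')^{-4}$, is also holomorphic. It is $O(|a||b|)$ by Schur's test and Koebe's theorem, because the map $X\to X^w$ distorts hyperbolic area by a bounded factor \cite{TT}.}

\item Let $G=2(2-\Delta)^{-1}$ on $X$, and write $u$ along $\alpha$ as a function of arclength, in the frame tangent to $\alpha$. Then $d\ell_\alpha(u)=\int_\alpha\operatorname{Re}u$, and Wolf's formula \cite{Wf} states that
$$
\Hess\ell_\alpha(u,u)=\int_\alpha G(u\bar u)+\int_\alpha\operatorname{Im}u\cdot(1-\partial_s^2)^{-1}\operatorname{Im}u .
$$

\item $\mu\{\rho\le x\}\ll x^4$, and the injectivity radius of $\T/\Gamma$ is $\gg\rho^C$. Almost every orbit is defined for all time, and the flow is mixing \cite{BMW}.
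\end{enumerate}

Since $\rho$ is Lipschitz, (G6) gives
\begin{equation}\label{eq:deep}
\mu\Big\{v:\min_{0\le t\le L}\rho(g_tv)\le y\Big\}\ll Ly^3\qquad\text{for }L\ge1.
\end{equation}
We also use two elementary facts. The kernel of $G$ on the hyperbolic plane is $\gg e^{-2d}$ at distance $d$. The complement $X_0$ of fixed small cusp neighborhoods carries a definite fraction of $\int u\bar u$, as one sees from the Fourier expansion in a cusp.

\subsection{Length functions along geodesics}

\head{Clairaut function} Let $\xi_\beta=i\nabla(\ell_\beta^2)$ and $c_\beta(v)=\la\xi_\beta,v\ra$.

\medskip
The field $\xi_\beta$ is Hamiltonian and generates twisting along $\beta$. Its flow preserves $\ell_\beta$ and the volume. For short $\beta$ we have $|\xi_\beta|\approx x_\beta^3$ and $\|\xi_\beta\|+|\nabla\xi_\beta|\ll1$.

\begin{lemma}[Clairaut relation]\label{lem:clairaut}
If $\beta$ is short, then $\la\nabla_u\xi_\beta,u\ra\ll e^{-c/\ell_\beta}|u|^2$. Hence $\partial_tc_\beta\ll e^{-c/\ell_\beta}$.
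\end{lemma}

\begin{proof}
Expand the quadratic differential of $u$ in a Laurent series on the collar of $\beta$, whose modulus is $\approx1/\ell_\beta$. On the core geodesic this gives $u=u_0+O(e^{-c/\ell_\beta}|u|)$ with $u_0$ constant. By (G5),
$$
\tfrac12\Hess(\ell_\beta^2)(u,u)=\ell_\beta^2\,u_0\bar u_0+\ell_\beta\int_\beta G(u\bar u)+O(e^{-c/\ell_\beta}|u|^2).
$$
The main terms are invariant under $u\mapsto iu$. By polarization, only the error contributes to $\Hess(\ell_\beta^2)(u,iu)=-\la\nabla_u\xi_\beta,u\ra$.
\end{proof}

\begin{lemma}\label{lem:slow}
If $x_\alpha\le x\le1$ on a geodesic segment of length $\tau\le1/x$, then its unit tangent vectors satisfy $|P_\alpha v|\ll x/\tau$.
\end{lemma}

\begin{proof}
By (G2), $|P_\alpha v|^2\ll\ell_\alpha''+x^4$. Since $0\le\ell_\alpha\le x^2$, we have $\ell_\alpha''\ll x^2/\tau^2$ somewhere. Finally, $|P_\alpha v|$ varies by $O(x^3\tau)$ along the segment.
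\end{proof}

\begin{lemma}\label{lem:repel}
For every $\eps>0$ there is $c>0$ such that, if $\rho$ is small and $|v|=1$, then some curve satisfies $x_\alpha\le\rho^c$ and $\Hess\ell_\alpha(v,v)\ge x_\alpha^{4+\eps}$.
\end{lemma}

\begin{proof}
Fix a small $a>0$. For some $k\le3g-3+n$, with $z=\rho^{a^k}$, no $x_\alpha$ lies in $(z,z^a)$. By the thick--thin decomposition, every point of $X_0$ is within $\log(1/\ell_\alpha)+Ca\log(1/z)$ of some curve with $x_\alpha\le z$. Here $C$ does not depend on $a$. By (G5),
$$
\Hess\ell_\alpha(v,v)\gg\int_Xv\bar v\,e^{-2d(\cdot,\alpha)} .
$$
So one of these curves has $\Hess\ell_\alpha(v,v)\gg\ell_\alpha^2z^{2Ca}\ge x_\alpha^{4+2Ca}$.
\end{proof}

\subsection{Curvature}

Write $K_ve=-R(e,v)v$, so that $K_v\ge0$. We use the Landau--Kolmogorov inequality in the following form. Suppose that a tensor has size at most $b\ge\rho^C$ on a Bers chart. Suppose also that its derivatives of each order $k$ are $O_k(\rho^{-C})$, with $C$ independent of $k$. Then its first two derivatives are $O_\eps(\rho^{-\eps}b)$ on a smaller ball, for every $\eps>0$. We call this \emph{interpolation}. By (G3) and (G4), the hypothesis on derivatives holds for $R$, $E_\alpha$ and $|\xi_\beta|^2$.

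\begin{lemma}\label{lem:curv}
Fix $\eps>0$. The following are true.
\begin{enumerate}[{\rm(1)}]
\item $|R(a,b)|\ll\|a\|\|b\|$, $|\nabla R|\ll\rho^{-3}$ and $|K_v|\ll\|v\|^2$. All sectional curvatures are at most $-c\rho^C$.
\item $\la(\nabla_JR)(e,v)v,e\ra\ll\rho^{-\eps}\|J\|\|v\||e|\la K_ve,e\ra^{1/2}$.
\item If $\alpha$ is short, $P=P_\alpha$ and $|v|=1$, then
$$
|PK_vJ-PK_{Pv}PJ|\ll\rho^{-\eps}x_\alpha^3\big(\|v\||J|+\|J\|\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two bounds follow from (G4) and the formula for the K\"ahler connection. The nonnegative numbers $\la K_ve,e\ra$ and $\la K_vie,ie\ra$ add up to $|\la R(v,iv)ie,e\ra|$. This gives the third bound, throughout a Bers chart.

The last assertion is due to Wolpert \cite{Wvan}; here is a short argument. By the Tromba--Wolpert formula \cite{Tr,W86}, the curvature of an orthonormal pair $a,b$ is a fixed negative multiple of
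$$
4\int fGf+\tfrac12\iint G(z,z')\,|a(z)b(z')-a(z')b(z)|^2,\qquad f=\operatorname{Im}(a\bar b).
$$
The first term is $\gg\la a,ib\ra^2$. The second is $\gg\rho^C(1-\la a,ib\ra^2)$, because the kernel is $\gg\rho^C$ on $X_0\times X_0$.

(2) In the Bers chart, $F(w)=\la K_ve,e\ra_w$ lies between $0$ and $C\|v\|^2|e|^2$. By interpolation, its second derivatives are $O(B)$ with $B=\rho^{-\eps}\|v\|^2|e|^2$. Since $F\ge0$, Taylor's formula gives $|\partial F(0)|^2\ll BF(0)$. At the origin, coordinate derivatives are covariant derivatives.

(3) Differentiate the formula in (G2) and apply interpolation to $E_\alpha$. This shows that the off-diagonal blocks of $R(a,b)$ with respect to $P$ are bounded by a multiple of
$$
\mathcal E(a,b)=\rho^{-\eps}x_\alpha^3\big(\|a\||b|+|a|\|b\|\big).
$$
Let $e=Pe$ be a unit vector, and write $u^\perp=u-Pu$. Up to $O(\mathcal E(J,v))$, we have $\la R(J,v)v,e\ra=\la R(Pv,e)J,v\ra$. Now split the last two entries along $P$. The mixed terms are $O(\mathcal E(Pv,e)|J|)$. By the Bianchi identity,
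$$
\la R(Pv,e)J^\perp,v^\perp\ra\ll\mathcal E(e,J^\perp)|Pv|+\mathcal E(J^\perp,Pv).
$$
All these errors have the required size, since $\|e\|\ll1/x_\alpha$, $|Pv|\ll x_\alpha\|v\|$ and $\|Pu\|\ll\|u\|$.
\end{proof}

\section{Distortion bounds for spheres}\label{sec:distortion}

\subsection{Riccati equation and Jacobians}

Fix $p\in\T$. Let $v=\nabla d(p,\cdot)$ and $U=U_p=\nabla v$. We regard $U$ and $K=K_v$ as operators on $v^\perp$. Along rays from $p$ we have $U'+U^2=K$. Comparison on the last $c\rho$ units of time, using Lemma \ref{lem:curv}(1), gives constants $c_1,C_1$ such that
\begin{equation}\label{eq:U}
\varkappa:=c_1\rho^{C_1}\le U\ll\rho^{-1}+d(p,\cdot)^{-1}.
\end{equation}

Let $\nu_p$ be the angular measure on rays from $p$, and define $j(p,q)$ by $dq=j(p,q)\,dt\,d\nu_p$. Then $(\log j)'=\tr U$. Thus the measure $d\mu\,dt$ on segments is a constant multiple of $dp\,dq/j(p,q)$. Constancy of the Wronskian shows that $j$ is symmetric and that
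\begin{equation}\label{eq:product}
j(p,q)=j(p,z)\,j(q,z)\det(U_p+U_q)(z)\qquad\text{for $z$ inside }[p,q].
\end{equation}
Let $J$ be a perpendicular Jacobi field vanishing at $p$, and put $\dot U=\nabla_JU$. Differentiating the Riccati equation gives, on $v^\perp$,
\begin{equation}\label{eq:dU}
\dot U'+U\dot U+\dot UU=\nabla_JK+[R(v,J),U],\qquad J(\log j)=\int\tr\dot U\,dt .
\end{equation}

\subsection{Polynomial bounds}

Let $\theta>0$ be a small constant, fixed in the next proof.

\head{Clock and level} The \emph{clock} of a segment is $N[p,q]=\int_{[p,q]}\varkappa\,dt$. The \emph{level} of $[p,q]$ at $q$ is
$$
\max_{z\in[p,q]}\rho(z)^{-1}e^{-\theta N[z,q]} .
$$

\begin{lemma}\label{lem:level}
There is $C_0$ with the following property. Let $[p,q]$ have length at least $1$ and level at most $Z\ge2$ at $q$. Let $\zeta=d(q,q')\le2Z^{-C_0}$.
\begin{enumerate}[{\rm(1)}]
\item Passing to the ray from $p$ through $q'$ moves each $z\in[p,q]$ by $O(\zeta e^{-N[z,q]})$. It changes clocks by at most $1$, and $\rho(z)$ and the level by a factor at most $2$.
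\item At $q'$, the gradient of $\log j(p,\cdot)$ and the third derivatives of $d(p,\cdot)$ are at most $Z^{C_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Move $q$ at unit speed for as long as the level is at most $2Z$. By \eqref{eq:U}, the perpendicular variation field satisfies $|J|\le e^{-N}$ and $|J'|\ll\rho^{-1}e^{-N}$, where $N=N[z,q]$. So $\log\rho(z)$ changes at rate $O(Ze^{-N/2})$, and clocks change at rate $O(Z)$. Part (1) follows by continuity.

The right side of the first equation in \eqref{eq:dU} is $O(\rho^{-4}e^{-N})$. For small $\theta$,
\begin{equation}\label{eq:weights}
\int\rho^{-4}e^{-N/4}\,dt=\int\rho^{-4}\varkappa^{-1}e^{-N/4}\,dN\ll Z^{4+C_1}.
\end{equation}
Since $U\ge0$, we get $|\dot U|\ll Z^Ce^{-N/2}$. A second integration bounds $J(\log j)$. Radial derivatives are bounded by \eqref{eq:U} and the Riccati equation.
\end{proof}

\head{Disc} In the situation of Lemma \ref{lem:level}, the \emph{disc of level $Z$} at $q$ is the set $\D$ of rays from $p$ that are within $Z^{-C_0}$ of $q$ at distance $d(p,q)$. We measure time on these rays from that moment, and we normalize $\nu_p$ to a probability on $\D$. The \emph{half disc} has half the radius.

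\medskip
We have $\nu_p(\D)\approx Z^{-C_0D}/j(p,q)$, where $D=\dim_\R\T-1$. Halving or doubling the radius changes this by a bounded factor. Any set of points of level at most $Z$ on a sphere can be covered, with bounded overlap, by discs centered in that set.

\begin{lemma}[Gluing]\label{lem:glue}
Consider finitely many segments of length at least $1$. Suppose that the final vector of each is $\zeta$--close to the initial vector of the next, and that $\rho\ge1/Z$ at these junctions. If $Z\ge2$ and $\zeta\le Z^{-C}$, then the geodesic joining the two extreme points passes within $Z^C\zeta$ of every junction. Here $C$ does not depend on the number of segments.
\end{lemma}

\begin{proof}
Move the endpoints to obtain a broken geodesic with angles $O(Z\zeta)$. The distance $f$ to the joining geodesic is convex on each piece. So it attains its maximum $f_0$ at a junction, where both one-sided derivatives are $O(Z\zeta)$. As $f\le f_0$, convexity gives $f'\ll Z\zeta$ on the next interval of length $c/Z$. On that interval, Riccati comparison gives $f''\gg Z^{-C}\min\{f,1\}$. Integrating, we get $f_0\le Z^C\zeta$.
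\end{proof}

\subsection{A sharper bound}

In Section \ref{sec:passages} the exponents matter, and Lemma \ref{lem:level} is too weak.

\begin{lemma}\label{lem:trace}
Let $[p,q]$ have length $t_1$. There is a function $\Theta\ge0$ such that $\int_t^{t_1}\Theta^2\le D(t_1-t)$ for all $t$, and such that for every $\eps>0$ and every $J$ as in \eqref{eq:dU},
$$
J(\log j)(q)\ll_\eps\int_0^{t_1}\rho^{-\eps}\big(\|v\|\|J\|+\|J'\|\big)\Theta\,dt .
$$
\end{lemma}

\begin{proof}
Solve $H'=UH+HU-I$ with $H(t_1)=0$. Since $U\ge0$, we have $0\le H\le t_1-t$. Put $\Theta^2=\tr(HKH)+\tr(HU^2H)$. Direct calculation gives
$$
\big(\tr(UH^2)+\tr H\big)'=\Theta^2+2\tr(UHUH)-D\ge\Theta^2-D .
$$
The differentiated function is nonnegative and vanishes at $t_1$. This proves the bound on $\Theta$.

Next, differentiate $\tr(H\dot U)$, which vanishes at both ends. By \eqref{eq:dU},
$$
J(\log j)(q)=\int_0^{t_1}\tr(H\nabla_JK)+\tr\big(R(v,J)[U,H]\big)\,dt .
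$$
The second term is $O(\|v\|\|J\|\Theta)$. For the first, let $e$ be a unit eigenvector of $H$. Then
$$
\la\nabla_JK\,e,e\ra=-\la(\nabla_JR)(e,v)v,e\ra-2\la R(e,J')v,e\ra .
$$
Use Lemma \ref{lem:curv}(1)--(2) and the Cauchy--Schwarz inequality for the nonnegative form $u\mapsto\la K_ue,e\ra$. The expression is then $O(\rho^{-\eps}(\|v\|\|J\|+\|J'\|)\la Ke,e\ra^{1/2})$. Multiply by the eigenvalue and sum over $e$.
\end{proof}

Put $\eps_0=10^{-3}$ and fix $A,\kappa\ge1$. Let $y$ be small and $1\le L\le1/y$.

\head{Admissible segment} A segment $[p,q]$ is \emph{$\kappa$--admissible} in either of two cases.
\begin{enumerate}[(a)]
\item $L\le y^{-2/3}$, the length lies in $[1/\kappa,\kappa L]$, and $\rho\ge y^A/\kappa$ along the segment. Moreover, each curve with $\min x_\alpha<y/\kappa$ satisfies $\max x_\alpha\le\kappa y^{-\eps_0}\min x_\alpha$. We call such curves \emph{frozen}.
\item It starts with a segment of length at least $1$ and of level at most $\kappa Z$ at its end, where $Z^{C_0}\le1/y$. The rest has length at most $\kappa L$ and satisfies $\rho\ge y/\kappa$.
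\end{enumerate}

\begin{lemma}\label{lem:adm}
Let $[p,q]$ be $\kappa$--admissible, with $y$ small. Then $\|v\|+|U|\ll1/y$ at $q$. Suppose that $q$ moves with $\|\dot q\|\ll1$ for a time at most $2s_0$, where
$$
s_0=y^{3/2+2\eps_0}/L .
$$
Then the segment stays $2\kappa$--admissible, and $j(p,q)$ changes by a factor $1+o(1)$. In case {\rm(a)}, so does each $x_\alpha$ at the point dividing the segment in any given ratio.
\end{lemma}

\begin{proof}
It suffices to bound derivatives while the segment is $2\kappa$--admissible. We start with case (a).

\head{Step 1 (Velocity)} By Lemma \ref{lem:slow}, frozen curves satisfy $|P_\alpha v|\ll y^{-\eps_0}x_\alpha$. Hence $\|v\|\ll1/y$, and Riccati comparison gives $|U|\ll1/y+1/t$ at time $t$. For the other short curves, (G2) gives
$$
|P_\alpha v|^2/x_\alpha^2\ll|x_\alpha'|/x_\alpha^2+x_\alpha''/y+1 .
$$
As $x_\alpha$ is convex and Lipschitz, this has integral $O(1/y)$ over a unit interval. Only boundedly many curves reach $x_\alpha\le1/2$ in a unit interval. Therefore $\int\|v\|^2\ll L/y$.

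\head{Step 2 (Frozen curves)} Let $\hat J$ be the Jacobi field with boundary values $0$ and $\dot q$. Then $|\hat J|\ll1$ and $|\hat J'|\ll1/y$. Put $B=1/y+\max\|\hat J\|$. Let $\alpha$ be frozen, with $P=P_\alpha$ and $a=\min x_\alpha<y$.

Using the connection $P\nabla$ on the range of $P$, solve $Y'=P\hat J'$ with $Y(0)=0$. By (G2), $|Y-P\hat J|\ll Ly^{-3\eps_0}a^3$. Apply Lemma \ref{lem:curv}(3) with $\eps=\eps_0/A$. Since $|K_{Pv}|\ll y^{-2\eps_0}$, we obtain
$$
Y''=PK_{Pv}Y+O(y^{-5\eps_0}a^3B).
$$
As $K_{Pv}\ge0$, we have $|Y|''\ge-Cy^{-5\eps_0}a^3B$. At the endpoint, $|P\dot q|\ll y^{-\eps_0}a$ by (G3). Since $L^2a^2\le y^{2/3}$, the maximum principle gives
$$
\max\big(|Y|+|P\hat J|\big)\ll a\big(y^{-\eps_0}+y^{1/2}B\big).
$$
By (G3), $B\ll1/y+y^{1/2}B$, hence $B\ll1/y$. Now $|Y|$ and $|Y''|$ are $O(a/y)$, and so is $|P\hat J'|=|Y'|$.

\head{Step 3 (Conclusion)} By (G4), each $\log x_\alpha$ changes at rate $O(1/y)$. The perpendicular part $J$ of $\hat J$ satisfies
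$$
\|J\|\ll1/y,\qquad\|J'\|\ll(1+|J'|)/y,\qquad\int|J'|^2\le\la J,J'\ra(q)\ll1/y .
$$
By Lemma \ref{lem:trace} and Cauchy--Schwarz, $J(\log j)\ll Ly^{-3/2-\eps_0}$. The radial derivative of $\log j$ is $O(1/y)$. Multiplying by $s_0$ proves case (a).

In case (b), the same bounds hold on the second part, where no curve is frozen. Lemma \ref{lem:level} controls the motion of the first part. By \eqref{eq:weights} and Cauchy--Schwarz, the first part contributes $O(Z^{C_0}\sqrt L)$ to the integral in Lemma \ref{lem:trace}, after increasing $C_0$ if necessary.
\end{proof}

\section{Dynamics of passages near the boundary}\label{sec:passages}

\head{Passage} Let $x$ be small and $0\le\tau\le1/x$. A curve $\beta$ makes an \emph{$(x,\tau)$--passage} along a geodesic if $x_\beta\le x$ on a time interval of length $\tau$. The \emph{width} of the passage is $\delta=x^4/\max\{x,\tau\}$.

\medskip
By Lemma \ref{lem:slow}, $c_\beta\ll\delta$ during the passage. Suppose that $x\ll y^{2\eps_0}$ and $\delta\ge y^C$. By Lemma \ref{lem:clairaut}, the bound $c_\beta\ll\delta$ then persists for a time $O(1/y)$, as long as $x_\beta\le y^{\eps_0}$.

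\subsection{The cost of one passage}

Fix $p$. Let $\mathcal P$ be a set of points $q$ with $[p,q]$ $\kappa$--admissible and with $d(p,q)$ in an interval of length $\kappa L$. Let $\mathcal P^+$ be the set obtained from $\mathcal P$ by flowing for time at most $s_0$ along the fields $\xi_\beta$ with $\beta$ short. Let $F$ be the set of rays from $p$ that meet $\mathcal P^+$.

\begin{lemma}\label{lem:cost}
Let $E$ be the set of rays containing an arc in $\mathcal P$ along which, for some $\beta$, $x_\beta$ decreases from $y^{\eps_0}/\kappa$ to $y^{2\eps_0}$ and $|c_\beta|\le C\delta$. If $y$ is small, then
$$
\nu_p(E)\le L^2y^{-1.51}\,\delta\,\nu_p(F).
$$
\end{lemma}

\begin{proof}
Write $\xi=\xi_\beta$ and $a=-\frac12v(|\xi|^2)$. Along the arc, $|\xi|^2$ drops by $\gg y^{6\eps_0}$. So for $a_0=cy^{6\eps_0}/L$, the integral of $a$ over the part of the arc where $a\ge a_0$ is $\gg y^{6\eps_0}$. Let $Q_\beta$ be the set of $q\in\mathcal P$ with $x_\beta\le y^{\eps_0}$, $|c_\beta|\le C\delta$ and $a\ge a_0$. Then
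\begin{equation}\label{eq:flux}
\nu_p(E)\ll y^{-6\eps_0}\sum_\beta\int_{Q_\beta}a\,\frac{dq}{j(p,q)}\cdot
\end{equation}

Follow the flow of $\xi$ for time $2s_0$ in both directions from a point of $Q_\beta$. By Lemma \ref{lem:adm}, $j$ changes by a bounded factor. By that lemma and interpolation,
$$
\xi(a)=-\tfrac12\Hess(|\xi|^2)(\xi,v)-\tfrac12d(|\xi|^2)(U\xi)\ll y^{-1-\eps_0}.
$$
So $a\ge a_0/2$ on this flow segment. By Lemma \ref{lem:clairaut} and $U\ge0$,
$$
\xi(c_\beta)=\la\nabla_\xi\xi,v\ra+\la U\xi,\xi\ra\ge a-O(e^{-c/\ell_\beta})\ge a/2 .
$$
Thus $c_\beta$ is monotone there. It follows that the integral of $a1_{Q_\beta}$ along any flow segment of duration $2s_0$ is $O(\delta)$.

The flow of $\xi$ preserves $dq$. Averaging over it for $|s|\le s_0$ gives
$$
\int_{Q_\beta}a\,\frac{dq}j\ll\frac\delta{s_0}\int_{\mathcal P^+\cap\{x_\beta\le1\}}\frac{dq}j\cdot
$$
Boundedly many curves are short at each point, and $\int_{\mathcal P^+}dq/j\ll L\,\nu_p(F)$. Insert this in \eqref{eq:flux}, and note that $3/2+8\eps_0<1.51$.
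\end{proof}

\subsection{Chains of passages}

\begin{proposition}\label{prop:chains}
For every $A$ there is $k_0$ such that the following holds for all small $x$ and all $0\le\tau\le1/x$. Outside a set of $\mu$--measure $\delta^A$, at most $k_0$ curves make an $(x,\tau)$--passage during the time interval $[0,\delta^{-2/9}]$.
\end{proposition}

\begin{proof}
Put $L=\delta^{-2/9}$ and $\delta_0=\delta$. Define $y_i=\delta_i^{1/2.9}$ and $\delta_{i+1}=y_i^3$. Then $L\le y_i^{-2/3}$. Say that $(x,\tau)$--passages have \emph{type} $0$, and that $(y_i,0)$--passages have type $i+1$. Passages of type $i$ have width $\delta_i$.

\head{Step 1 (Admissible chains)} Fix $i$ and $y=y_i$, and let $(x',\tau')$ be the parameters of type $i$. Let $E_k(\kappa)$ be the set of rays from $p$ having a $\kappa$--admissible initial segment, as in case (a), with the following property. After time $1/\kappa$, it contains $k$ disjoint intervals. Each of them starts with $x_\beta\ge y^{\eps_0}/\kappa$, for some $\beta$, and ends with a $(\kappa x',\tau'/\kappa)$--passage of $\beta$.

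Let $\mathcal P$ be the set of $q$ such that $[p,q]$ is $\kappa$--admissible and contains $k-1$ such intervals. By Lemma \ref{lem:adm}, rays meeting $\mathcal P^+$ belong to $E_{k-1}(2\kappa)$. Apply Lemma \ref{lem:cost} to the descent before the last passage. Since $2.9-1.51-\frac43>\frac1{20}$,
$$
\nu_p(E_k(\kappa))\le y^{1/20}\,\nu_p(E_{k-1}(2\kappa)).
$$
Hence $\nu_p(E_k(\kappa))\ll y^{k/20}$ for fixed $k$ and $\kappa$, uniformly in $p$.

\head{Step 2 (Extracting a chain)} Choose $m=m(A)$ with $y_m\le\delta^{A+1}$. By \eqref{eq:deep}, we may assume that $\rho>y_m$ on $[0,L]$. Let $n_i$ be the number of curves making a passage of type $i$, so that $n_{m+1}=0$. If $n_0>k_0$, then $n_i\ge k_1(n_{i+1}+1)$ for some $i\le m$, where $k_1\to\infty$ as $k_0\to\infty$.

Put $y=y_i$. Cut $[0,L]$ whenever some $x_\alpha$ crosses one of the values $y^{1+l\eps_0}$, $l=0,1,\dots$. By convexity there are $O(n_{i+1}+1)$ pieces. On each piece, every curve satisfies $x_\alpha\ge y$ or is frozen.

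Now consider the intervals $\{x_\beta\le y^{\eps_0}\}$ of the $n_i$ curves of type $i$. Only boundedly many of them meet any unit interval. So, given $k$, if $k_1$ is large then one piece contains $k$ disjoint such intervals at distance at least $3$ from its ends. Therefore the orbit belongs to $E_k(2)$ at some integer time in $[0,L]$. By Step 1 and the invariance of $\mu$, this event has measure $O(Ly^{k/20})$. Take $k$ large and sum over $i\le m$.
\end{proof}

\subsection{Good times}

Fix $0<\eps<1/100$. Let $T$ be large and put $h=T^\eps$.

\head{Good time} A time $s$ is \emph{good} for an orbit if $\rho\ge h^{-2}$ on $[s-h,s]$ and the clock of this interval is at least $h^{1/2}$.

\begin{proposition}\label{prop:good}
The following are true.
\begin{enumerate}[{\rm(1)}]
\item Outside a set of $\mu$--measure $O(T^{-8+9\eps})$, at least $99\%$ of the times in $[0,T]$ are good.
\item There is $\eps_1>0$, independent of $\eps$, with the following property. On a disc or half disc of level $Z\le T^{\eps_1}$, with probability $1-O(T^{-1/20})$, at least $99\%$ of the times in $[0,T]$ are good and $\rho\ge T^{-2}$ on $[0,T]$.
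\end{enumerate}
\end{proposition}

\begin{proof}
Put $x_*=T^{-1+\eps}$. An $(x_*,1/x_*)$--passage is called \emph{long}. Fix a small $c_2>0$, to be chosen in Step 1. Consider all $x=2^lx_*\le T^{-c_2}$ with $l\ge0$, and all $\tau=2^{-l'}/x\ge x$ with $l'\ge0$, together with $\tau=0$. Cover $[0,T]$ by overlapping intervals of length $\delta^{-2/9}\ge2\tau$ and apply Proposition \ref{prop:chains}. For any given $A$, outside a set of measure $O(T^{-A})$, all these pairs satisfy
\begin{equation}\label{eq:count}
\#\{\text{curves making an $(x,\tau)$--passage in }[0,T]\}\ll1+T\delta^{2/9}.
\end{equation}

\head{Step 1 (Counting times)} Assume \eqref{eq:count}, and assume that there is no long passage. We claim that $99\%$ of the times are good.

Fix $x$. Sum \eqref{eq:count} over dyadic durations, using $\tau\delta^{2/9}\le x^{1/9}$. The curves that satisfy $x_\alpha\le x$ for a time less than $1/x$ do so for a total time $O(x^{-1}+Tx^{1/9})$. For $x=x_*$ there are no other curves. For $x>x_*$ there are $O(1+Tx^{10/9})$ others. By convexity of $\ell_\alpha$, each of them satisfies both $x_\alpha\le x$ and $\ell_\alpha''\ge(x/2)^{4+\eps}$ for a time $O(x^{-1-\eps/2})$.

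Let $a>0$. By Lemma \ref{lem:repel}, each time with $\rho\le T^{-a}$ has been counted for some $x$, provided $c_2=c_2(a,\eps)$ is small. Hence these times have measure $O(T^{1-c})$.

Choose $a<\eps$ so that $\varkappa\ge2h^{-1/2}$ whenever $\rho\ge T^{-a}$. Then the clock condition fails only for a set of times of measure $o(T)$. By \eqref{eq:count}, the set $\{\rho\le h^{-2}\}$ is covered by $O(1+Th^{-4/3})$ intervals of total length $o(T)$. So its $h$--neighborhood also has measure $o(T)$. The claim follows.

\head{Step 2 (Liouville measure)} By Lemma \ref{lem:slow}, a long passage spends a time $1/x_*$ in the set where $x_\alpha\le x_*$ and $|P_\alpha v|\ll x_*^2$ for some $\alpha$. This set has measure $O(x_*^4\cdot x_*^4)$. So the orbits with a long passage in $[0,T]$ have measure $O(Tx_*^9)$. This proves (1).

\head{Step 3 (Discs)} Let $\D$ be the disc at $q$, with center of the sphere $p$. Take $L=T$ and $y=T^{-1.4}$. Choose $\eps_1$ so that $Z^{C_0}\le1/y$ and $y^{\eps_0}<1/(2Z)$. Let $\mathcal P$ be the set of points on rays of $\D$, at times in $[0,T]$, up to which $\rho\ge y$. They are admissible as in case (b). The rays meeting $\mathcal P^+$ lie in the disc of twice the radius.

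By Lemma \ref{lem:cost}, the probability of reaching depth $y$ is $O(T^2y^{1.49})=O(T^{-1/20})$. The probability of making a long passage before doing so is $O(T^2y^{-1.51}x_*^5)=O(T^{-1/2})$.

It remains to bound the set $E\subset\D$ of rays that keep $\rho\ge y$ and violate \eqref{eq:count}. For such a ray, let $z$ be its point at time $0$, and let $z'$ be its point at a time in $[T,T+T^{-3}]$. Let $d(\tilde z,z)\le T^{-C}$. By \eqref{eq:U}, \eqref{eq:product} and Lemma \ref{lem:level},
$$
j(p,z')\ge T^{-C}j(p,q)\,j(\tilde z,z').
$$
The segment $[\tilde z,z']$ violates the analogue of \eqref{eq:count} for $(2x,\tau/2)$--passages. Integrate over $(\tilde z,z')$ and use the injectivity radius bound in (G6). The probability of $E$ is then at most $T^C$ times the $\mu$--measure of such a violation. It is therefore $O(T^{C-A})$, with $C$ independent of $A$. This proves (2).
\end{proof}

\section{Construction of meetings}\label{sec:meetings}

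We now bring two rays close together, in space and in time, at a polynomial cost in probability. We start with discs of bounded level.

\begin{lemma}[Synchronization]\label{lem:sync}
Given $Z_0\ge2$, there is $C$ with the following property. For small $r$ and any two discs of level at most $Z_0$, there are a ray in each half disc and times $0<s<s'\le C\log(1/r)$ such that:
\begin{enumerate}[{\rm(1)}]
\item The vectors of the two rays at time $s$ are $r$--close in $M$.
\item On each ray, the initial segments ending at times $s$ and $s'$ have level at most $C$ at their ends, and $\int_0^{s'}\rho^{-1}\le C\log(1/r)$.
\item On each ray, $\int_s^{s+t}\rho^{-2}\le Ct$ for $t\le s'-s$, and the clock of $[s,s']$ is at least $\log(1/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build the rays from orbit segments, and then adjust their lengths.

\head{Step 1 (Blocks and connectors)} The function $\rho^{-2}$ is integrable by (G6). By the maximal ergodic theorem, for large $C_*$ the compact set
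$$
\Lambda=\Big\{v\in M:\Big|\int_0^t\rho^{-2}(g_sv)\,ds\Big|\le C_*|t|\text{ for all }t\in\R\Big\}
$$
has positive measure. Along the orbit of $v\in\Lambda$ we have $\rho(g_tv)\gg1/(1+|t|)$. By Jensen's inequality, the clock between times $0$ and $t$ is $\gg|t|$. A \emph{block} is an orbit segment of length at least $1$ whose two end vectors lie in $\Lambda$. Blocks have bounded level at both ends.

Let $\zeta_0$ be a small constant. By mixing, there is a finite family of orbit segments of one common length, called \emph{connectors}, that join any two vectors with $\rho\ge\min\{1/Z_0,C_*^{-1/2}\}$ up to errors $\zeta_0$.

A \emph{word} is a chain of blocks and connectors in $\T$ with junction errors at most $\zeta_0$. It may be preceded by the central ray of one of our discs, up to time $0$. Its \emph{shadow} is the geodesic joining its ends. By Lemma \ref{lem:glue}, the shadow passes within $O(\zeta_0)$ of all junctions. Apply Lemma \ref{lem:level} at both ends of a block. Along the block, the shadow has comparable depth, and it passes within $O(e^{-cl})$ of the points at distance at least $l$ from both ends. Along connectors it stays in a compact set, by (G1).

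\head{Step 2 (Loops with a prescribed difference of lengths)} By the ergodic theorem and Egorov's theorem, there is $\Lambda'\subset\Lambda$ of positive measure whose orbits visit $\Lambda$ during $[l,2l]$ and during $[-2l,-l]$ for all large $l$. By Fubini's theorem, $\Lambda'$ meets some great circle of some unit tangent sphere $T_o^1$ in a set of positive measure. Let $v_*\in\Lambda'$ be a density point of that set.

Let $\sigma$ be small and $l=C\log(1/\sigma)$, so that the errors $e^{-cl}$ above are at most $\sigma^4$. For $v\in\Lambda'$, let $v^-$ and $v^+$ be blocks with lengths in $[l,2l]$ that end and start at $v$. For $v,w\in\Lambda'\cap T_o^1$ close to $v_*$, consider the word
$$
\la v,w\ra=(v_*^+,\ \text{connector},\ v^-,\ w^+,\ \text{connector},\ v_*^-).
$$
We choose the first connector depending only on $v$, and the second depending only on $w$. We call this word a \emph{loop of order $\sigma$}, and write $\mathcal L(v,w)$ for the distance between its ends. We claim that there is $c_3\in(0,1/4)$ such that, for each $\Delta\in[0,\sigma]$, some $v,w$ satisfy
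\begin{equation}\label{eq:loops}
\mathcal L(v,v)+\mathcal L(w,w)-\mathcal L(v,w)-\mathcal L(w,v)=\Delta+O(\sigma^{1+2c_3}).
\end{equation}

If $\Delta\le\sigma^2$, take $v=w=v_*$. Otherwise, let $B>0$ be the sum of the Hessians at $o$ of the two Busemann functions of $v_*$, restricted to $v_*^\perp$. Let $e$ be the unit tangent to the great circle at $v_*$, and define $\zeta>0$ by $\zeta^2\la B^{-1}e,e\ra=\Delta$. Since $v_*$ is a density point, there are $v,w\in\Lambda'$ on the circle, at angle $\zeta$ from each other and within $2\zeta$ of $v_*$.

Let $a_v$ and $b_w$ be the ends of $\la v,w\ra$, and put $f=d(a_v,\cdot)+d(b_w,\cdot)$. By Step 1, $\nabla f(o)=v-w+O(\sigma^4)$. By Lemma \ref{lem:level}, $f$ has bounded third derivatives near $o$.

Jacobi fields along the orbit of $v_*$ grow at most exponentially, since $|K|\ll\rho^{-2}$. So the geodesics from $o$ to $a_v$ and $b_w$ stay $\zeta^{1/2}$--close to that orbit for a time $c\log(1/\zeta)$. Solutions of the Riccati equation forget their initial data at an exponential rate in the clock. Hence $\Hess f(o)=B+O(\zeta^c)$ on $v_*^\perp$. Minimizing $f$ on a transversal through $o$ gives
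$$
\mathcal L(v,w)=d(a_v,o)+d(o,b_w)-\tfrac12\Delta+O(\zeta^{2+c}+\sigma^4).
$$
The same formula holds for $\mathcal L(w,v)$. For $\mathcal L(v,v)$ and $\mathcal L(w,w)$ it holds without the term $\frac12\Delta$. This proves \eqref{eq:loops}.

\head{Step 3 (Iteration)} Fix a small $\sigma_0$, and put $\sigma_{k+1}=\sigma_k^{1+c_3}$. Start each of two words with the central ray of its disc. Continue with a connector of accuracy $\sigma_0^2$, and then with the block $v_*^-$ of order $\sigma_0$. By mixing, these two connectors can be taken of equal length and from a fixed finite family. The two shadows then end at lifts of $o$, at times that differ by at most $\sigma_0$.

Suppose that the times differ by $\Delta\le\sigma_k$. Append $\la v,v\ra\la w,w\ra$ to the word that arrives earlier and $\la v,w\ra\la w,v\ra$ to the other, with loops of order $\sigma_k$ satisfying \eqref{eq:loops}. Each lift of $o$ between two loops is an interior point of a long block $v_*^-v_*^+$. So, by Step 1, distances add up with error $O(\sigma_k^2)$. The new times differ by at most $\sigma_{k+1}$.

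Stop at the first $k$ with $\sigma_k\le r^2$, and append a block $v_*^+$ of order $\sigma_k$ to both words. Let $s$ and $s'$ be the times at which this block starts and ends. For the two shadows they agree up to $O(r^2)$, and we use common values. The total length is $\ll\sum_{i\le k}\log(1/\sigma_i)\ll\log(1/r)$.

The shadows lie in the half discs if $\zeta_0$ is small. They satisfy $\rho\gg1/\log(1/r)$ after time $0$, and the last block $v_*^-v_*^+$ has both halves of length $\approx\log(1/r)$. Properties (1)--(3) now follow from Step 1.
\end{proof}

Let $Z_1$ be a large constant, fixed in the next proof.

\head{Meeting} Two rays \emph{meet at time $s$ with precision $r$} if their vectors at time $s$ are $r$--close in $M$ and each ray satisfies the following. Its past and its future have level at most $Z_1$ at time $s$, and the clock of $[s,s+t]$ is at least $t^{1/2}/Z_1$ for all $t\ge1$.

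\begin{proposition}\label{prop:meet}
There is $C_2$ such that the following holds for all $Z\ge2$ and all small $r$. Choose two rays independently from two discs of level $Z$. With probability at least $(r/Z)^{C_2}$, they meet with precision $r$ at all times of some interval of length $1/Z_1$ in $[0,(Z/r)^{C_2}]$.
\end{proposition}

\begin{proof}
Let $Z$ be larger than a suitable constant $Z_0$. Apply Proposition \ref{prop:good}(2) to the half discs, with $T=Z^{1/\eps_1}$ and $\eps=\eps_1/4$. There is a time $t\le T$ that is good for both rays, with $\rho\ge T^{-2}$ up to that time, with probability at least $1/2$. At time $t$, their levels are at most $h^2=Z^{1/2}$.

Cover these rays, with bounded overlap, by discs of level $Z^{1/2}$ at time $t$. By Lemma \ref{lem:level}, the new discs are contained in the original ones, because the intervening clock is at least $h^{1/2}$. So we can replace $Z$ by $Z^{1/2}$ at the cost of a constant factor in probability and a time $Z^{1/\eps_1}$. After $O(\log\log Z)$ steps we have $Z\le Z_0$.

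Now apply Lemma \ref{lem:sync} with $cr$ in place of $r$, and take discs of bounded level at time $s'$ around the two rays. They lie in the original discs. Their relative measures are at least $r^C$, since $(\log j)'\ll1/\rho$. All their rays are $r$--close during an interval of fixed length at $s$.

Finally, apply Proposition \ref{prop:good}(2) to these discs for all dyadic $T\ge T_0$. If $T_0$ is large, at least half of the rays satisfy $\rho\ge T^{-2}$ on $[s',s'+T]$, and have clock at least $T^{1/2}$ there, for all these $T$. Together with Lemma \ref{lem:sync}(2)--(3), this gives the remaining conditions for a large constant $Z_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and statistical limit laws}\label{sec:conclusion}

Fix a small $\eps>0$, and fix $\eta\in(0,1]$ and $B\ge1$. All orbit segments in this section have length $O(T^B)$. A segment is \emph{shallow} if $\rho\ge T^{-A}$ along it, where $A=B+30$. By \eqref{eq:deep}, the other segments have measure $O(T^{-30})$. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$.

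\head{Regular function} A function $\Psi$ on $M$ is \emph{regular} on a time interval $I$ if $\Psi\ll1$ and
$$
|\Psi(v)-\Psi(w)|\le T^C\sup_{t\in I}d(g_tv,g_tw)^\eta
$$
for all orbits with $\rho\ge T^{-A-1}$ on $I$. The same definition applies to pairs of orbits.

\begin{proposition}\label{prop:cov}
There is $m=m(\eps)$ with the following property. Let $t_1+T\le t_2\ll T^B$. Suppose that $\Psi$ is regular on $[0,t_1]$, and that $\Phi,\partial_t\Phi,\dots,\partial_t^{m+2}\Phi$ are regular on $[t_1+T,t_2]$. Then
$$
\int\Psi\Phi\,d\mu-\int\Psi\,d\mu\int\Phi\,d\mu\ll T^{-8+9\eps}.
$$
\end{proposition}

We prove this in the next three subsections. Put $h=T^\eps$, $r=1/h$ and $b=h^{3C_2+1}$. We use good times as in Section \ref{sec:passages}, with this $h$.

\subsection{Switching two orbits}

Let $\mathbf m$ be the product of two copies of $d\mu\,dt$, viewed as a measure on pairs $(\gamma,\gamma')$ of segments starting at time $0$. Suppose that their vectors at time $s$ are $O(r)$--close, with $\rho\gg1$. Lift them to $[p,q]$ and $[p',q']$ so that these vectors stay close.

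\head{Switch} Define $S_s(\gamma,\gamma')=([p,q'],[p',q])$.

\medskip
This map is an involution, and its Jacobian for $\mathbf m$ is
$$
\mathcal R_s=\frac{j(p,q)\,j(p',q')}{j(p,q')\,j(p',q)}\cdot
$$
Let $S_s^0$ and $\mathcal R_s^0$ be the same objects for the restrictions to $[s-2b,s+2b]$.

Choose a cutoff $0\le\vartheta_s\le1$, regular on $[s-b,s+b]$, as follows. It equals $1$ when the vectors at time $s$ are $C_3r$--close and, on both orbits, the intervals $[s-b,s]$ and $[s,s+b]$ have level at most $2Z_1$ at $s$ and clock at least $\log^2T$. It vanishes when one of these conditions fails by a factor $2$. As in the Metropolis rule, put
$$
\chi_s=\min\{\vartheta_s,\ \mathcal R_s^0\cdot\vartheta_s\circ S_s^0\}.
$$
This function is regular on $[s-2b,s+2b]$, by convexity and Lemma \ref{lem:level}.

Suppose that the orbits meet at $s$ with precision $r$, and that both have clock at least $2\log^2T$ on $[s-b,s]$. For a large constant $C_3$, Lemmas \ref{lem:level} and \ref{lem:glue} give $\vartheta_s=\vartheta_s\circ S_s^0=1$. With \eqref{eq:U} and \eqref{eq:product}, they also give $\mathcal R_s^0\approx1$. So $\chi_s\gg1$ in this case.

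\begin{lemma}\label{lem:switch}
Let $(\gamma,\gamma')$ be shallow with $\vartheta_s>0$, and let $(\tilde\gamma,\tilde\gamma')=S_s(\gamma,\gamma')$. The following hold up to negligible errors.
\begin{enumerate}[{\rm(1)}]
\item Before time $s-b$, the segments $\tilde\gamma,\tilde\gamma'$ coincide with $\gamma,\gamma'$. After time $s+b$ they coincide with time shifts of $\gamma',\gamma$.
\item Their lengths are $|\gamma'|+\Delta_s$ and $|\gamma|+\Delta_s'$, where $\Delta_s/r$ and $\Delta_s'/r$ are regular on $[s-2b,s+2b]$.
\item $\chi_s=\mathcal R_s\cdot\chi_s\circ S_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The whole past and future of each segment have bounded level at $s$. By Lemma \ref{lem:glue}, the switched segments pass within $O(r)$ of the junction. By Lemma \ref{lem:level}, this displacement becomes negligible after a clock $c\log^2T$. This proves (1). It also proves (2), with
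$$
\Delta_s=d(\gamma(s-2b),\gamma'(s+2b))-4b
$$
and the symmetric formula for $\Delta_s'$. Furthermore, $S_s$ and $S_s^0$ agree on $[s-b,s+b]$ up to a negligible error.

For (3), let $z_1=\gamma(s-2b)$ and $z_4=\gamma(s+2b)$. Choose $z_2$ and $z_3$ between them so that the points $z_1,z_2,\gamma(s),z_3,z_4$ are separated by clocks at least $\frac14\log^2T$. By the Riccati equation, $U_p-U_{z_1}$ is negligible at $z_2$, and $U_q-U_{z_4}$ is negligible at $z_3$. So \eqref{eq:product} gives, with negligible relative error,
$$
j(p,q)=j(z_1,z_4)\,\frac{j(p,z_2)}{j(z_1,z_2)}\,\frac{j(z_3,q)}{j(z_3,z_4)}\cdot
$$
The same formula holds for the other three segments. By Lemma \ref{lem:level}(2), the two fractions are insensitive to negligible displacements. They therefore cancel in $\mathcal R_s$, and $\mathcal R_s/\mathcal R_s^0-1$ is negligible.

Hence $\chi_s$ differs negligibly from $\min\{\vartheta_s,\mathcal R_s\cdot\vartheta_s\circ S_s\}$, and the same is true at the switched pair. This last function satisfies (3) exactly, because $S_s$ is an involution.
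\end{proof}

\subsection{Most pairs switch}

Fix $m\ge8/\eps$. Let $I\subset[t_1,t_1+T]$ be an interval of length $T/(2m)$. Divide it into intervals $I_1,I_2,\dots$ of length $20b$, discarding a remainder. Let $I_k^\circ$ be $I_k$ with intervals of length $2b$ removed at both ends. Define
$$
\bar\chi_k=\frac1{20b}\int_{I_k^\circ}\chi_s\,ds,\qquad W_k=\prod_{i<k}(1-\bar\chi_i).
$$
Let $W$ be the product over all $i$. Put $w_s=W_k\chi_s/(20b)$ for $s\in I_k^\circ$, and $w_s=0$ otherwise. Then
\begin{equation}\label{eq:partition}
W+\int_Iw_s\,ds=1 .
\end{equation}
We write $\mathbb E$ for integration with respect to $\mu\times\mu$.

\begin{lemma}\label{lem:hit}
If $\eps$ is small, then $\mathbb EW\ll T^{-8+9\eps}$.
\end{lemma}

\begin{proof}
Let $s$ be in the middle half of $I_k$. Let $G_s$ be the event that both orbits are shallow and that $s$ is good for both. On $G_s$, the segments $[0,s]$ have level at most $h^2$ at $s$.

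Fix the two initial points. Cover $G_s$, with bounded overlap, by products of discs of level $h^2$ at time $s$. On each product, $W_k$ is constant up to a negligible error, since it is regular on the times before $I_k$ and $s$ is good. By Proposition \ref{prop:meet}, the average of $\bar\chi_k$ over the product is at least $h^{-C}$. Thus
$$
\mathbb E[W_k1_{G_s}]\le h^C\,\mathbb E[W_k\bar\chi_k]+O(T^{-30}),
$$
where $C$ does not depend on $\eps$.

Now group the intervals $I_k$ into $20$ consecutive stretches, each of length $\approx T$. Let $W^-$ and $W^+$ be the values of the product before and after one stretch. Apply Proposition \ref{prop:good}(1) to this stretch; replacing $T$ by $cT$ there, with $h$ unchanged, does not affect its proof. Outside a set of measure $O(T^{-8+9\eps})$, the event $G_s$ holds for a set of times of measure $\gg T$ in the middle halves.

Integrate the last inequality over these middle halves. Since $W_k\bar\chi_k=W_k-W_{k+1}$, the sum telescopes:
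$$
\mathbb EW^+\ll T^{-1}bh^C\,\mathbb EW^-+T^{-8+9\eps}.
$$
If $\eps$ is small, then $bh^C\le T^{1/2}$. Iterating $20$ times proves the lemma.
\end{proof}

\subsection{Decay of correlations}

\begin{proof}[Proof of Proposition \ref{prop:cov}]
We may assume that $\int\Phi\,d\mu=0$. For a bounded function $f$ supported in $[-1,1]$, put
$$
\mathcal I(\Psi,f)=\iint f(t)\,\Psi\cdot(\Phi\circ g_t)\,d\mu\,dt .
$$
Regard $(v,t)$ as a segment $\gamma$ of length $t_2+t$. Then $\Psi(\gamma)$ depends on its initial part, and $\Phi(\gamma):=\Phi(g_tv)$ depends on its final part. Abbreviate $f(\gamma)=f(|\gamma|-t_2)$. Let $f_0$ be a smooth probability density supported in $[-1,1]$. Then
$$
\mathcal I(\Psi,f)=\int\Psi(\gamma)\Phi(\gamma)f(\gamma)f_0(\gamma')\,d\mathbf m .
$$

Let $f$ be of class $C^k$, with $1\le k\le m$. Let $I$ be the interval of length $T/(2m)$ that immediately follows the interval on which $\Psi$ is regular. Insert \eqref{eq:partition}. By Lemma \ref{lem:hit}, the term with $W$ is $O(T^{-8+9\eps})$.

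In the term with $w_s$, change variables by $S_s$. By Lemma \ref{lem:switch}(1), $\Psi$ and $W_k$ change negligibly, and $\Phi(\gamma)$ becomes $\Phi(\gamma')$. By parts (2) and (3), the term equals
$$
\int w_s\,\Psi(\gamma)\,\Phi(\gamma')\,f(|\gamma'|-t_2+\Delta_s)\,f_0(|\gamma|-t_2+\Delta_s')\,d\mathbf m+O(T^{-20}).
$$
The error accounts for the pairs that are not shallow, before or after the switch. Integrating over the length $|\gamma|$ removes the factor $f_0$.

Now expand $f$ by Taylor's formula in $\Delta_s=O(r)$, and integrate over $s$. By \eqref{eq:partition}, the term of order zero is
$$
\int\mathbb E\big[(1-W)\,\Psi(v)\,\Phi(g_tv')\big]f(t)\,dt\ll\mathbb EW,
$$
because $\Phi$ has mean zero. We obtain
\begin{equation}\label{eq:recursion}
\mathcal I(\Psi,f)=\sum_{i=1}^{k-1}r^i\,\mathcal I(\Psi_i,f^{(i)})+O(r^k+T^{-8+9\eps}),
\end{equation}
where
$$
\Psi_i(v')=\frac1{i!}\int_{\{v\text{ shallow}\}}\Psi(v)\int_Iw_s(v,v')\Big(\frac{\Delta_s(v,v')}r\Big)^ids\,d\mu(v).
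$$
The functions $\Psi_i$ are bounded, by \eqref{eq:partition}. They are regular on the interval from $0$ to the end of $I$.

Start with $f\in C^m$, and apply \eqref{eq:recursion} repeatedly. Each step gains at least one power of $r$ and uses a time $T/(2m)$. After at most $m$ steps,
$$
\mathcal I(\Psi,f)\ll r^m+T^{-8+9\eps}\ll T^{-8+9\eps}.
$$
Finally, cut off the function $t_+^{m+1}/(m+1)!$ smoothly. This writes the Dirac mass at $0$ as $f_1+f_2^{(m+2)}$, with $f_1,f_2\in C^m$ supported in $[-1,1]$. Apply the last estimate to $(\Phi,f_1)$ and to $(\partial_t^{m+2}\Phi,f_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize the observables. Apply Proposition \ref{prop:cov} with $\Psi=\phi$, $\Phi=\psi\circ g_T$, $t_1=0$ and $t_2=T$. Since $\eps$ is arbitrarily small, the theorem follows.
\end{proof}

\subsection{Statistical limit laws}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
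Replace $\phi$ by $\int f_0(s)\,\phi\circ g_s\,ds$. This changes $\phi$ by a bounded coboundary, so it changes $\phi_t$ by $O(1)$. The new function and all its flow derivatives are regular on $[-1,1]$. So Proposition \ref{prop:cov} applies to products of their translates, with error $O(T^{-7})$.

In particular, the correlation function $\mathcal C(t)$ of $\phi$ is $O((1+|t|)^{-7})$. Hence
$$
\int\phi_t^2\,d\mu=\sigma^2t+O(1),\qquad\sigma^2=\int_\R\mathcal C(t)\,dt .
$$
So $\sigma=0$ if and only if $\phi_t$ is bounded in $L^2$, that is, if and only if $\phi$ is an $L^2$ coboundary.

Given times $t_1\le t_2\le t_3\le t_4$, split the product at the largest gap. This gives
$$
\int\prod_{i=1}^4\phi\circ g_{t_i}\,d\mu\ll(1+t_4-t_1)^{-7}+|\mathcal C(t_2-t_1)\,\mathcal C(t_4-t_3)| .
$$
Therefore $\int\phi_t^4\,d\mu\ll t^2$ for all $t>0$, and the rescaled processes are tight by Kolmogorov's criterion.

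For the finite-dimensional distributions we use Bernstein's method. Divide $[0,T]$ into intervals of length $T^{3/4}$ separated by gaps of length $T^{1/2}$. The gaps contribute $o(T^{1/2})$ in $L^2$. Let $Y_k$ be the integral of $\phi$ over the $k$--th interval, divided by $T^{1/2}$, and let $a_k$ be bounded real numbers.

Each $\exp(ia_kY_k)$ is regular, and so are its flow derivatives, since $\partial_tY_k$ is a difference of two translates of $T^{-1/2}\phi$. Apply Proposition \ref{prop:cov} at each gap, with $B=2$. We get
$$
\int\prod_k\exp(ia_kY_k)\,d\mu=\prod_k\int\exp(ia_kY_k)\,d\mu+O(T^{1/4}\,T^{-7/2}).
$$
So the $Y_k$ may be replaced by independent copies. Their variances are $\sigma^2T^{-1/4}+O(T^{-1})$, and $\sum_k\int Y_k^4\,d\mu\ll T^{-1/4}$. Lyapunov's theorem shows that the finite-dimensional distributions converge to those of Brownian motion with variance $\sigma^2$.
\end{proof}

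\end{document}
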